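\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\pV}{\mathbf{V}}
\newcommand{\pP}{\mathbf{P}}
\newcommand{\pX}{\mathbf{X}}
\newcommand{\pO}{\mathbf{O}}
\newcommand{\pN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The Horoball Packing Problem in Dimension Nine}
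\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A paper of Zymaris \cite{Zym} describes horospheres of any dimension by Lipschitz spinors, and their relative positions by lambda lengths. A horoball packing is then a family of spinors whose lambda lengths all have magnitude at least one. The greatest density of such a packing has been known only in $\hyp^2$ and $\hyp^3$, where B\"or\"oczky's simplicial bound is attained.

We solve the problem in $\hyp^9$. Every horoball of every packing has density at most $1/(4\zeta(5))$ in its Dirichlet--Voronoi cell. This is the density of the packing given by the primitive null vectors of the even unimodular Lorentzian lattice $I\!I_{9,1}$, which we show is the only optimal packing with a symmetry group of finite covolume. The sharp bound on the cusp density of hyperbolic $9$-manifolds and orbifolds follows, together with the case of equality.
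\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}
\subsection{Background}
Penner \cite{Pen} measured the position of one horocycle relative to another by a lambda length. Mathews \cite{Mat} expressed lambda lengths in $\hyp^3$ through two-component spinors, Mathews and Varsha \cite{MV} did the same in $\hyp^4$, and Zymaris \cite{Zym} has now done so in every dimension. The lambda length $\lambda$ between two horospheres at signed distance $d$ has $|\lambda|=e^{d/2}$, so it records whether the horoballs overlap, touch or are disjoint. Mathews and Zymaris \cite{MZ} used this to extend Descartes' circle theorem.

The basic global question about the condition $|\lambda|\geq 1$ is how much of hyperbolic space can be filled by horoballs that satisfy it. The question matters beyond discrete geometry. Disjoint cusp neighbourhoods in a hyperbolic orbifold lift to a horoball packing, and bounds on its density underlie the volume estimates of Meyerhoff \cite{Mey}, Adams \cite{Ada}, Kellerhals \cite{Kel2} and Hild \cite{Hil}.

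B\"or\"oczky \cite{Bor} bounded the density in $\hyp^n$ by the density $d_n(\infty)$ of $n+1$ mutually tangent horoballs in the regular ideal simplex spanned by their centres; see also Kellerhals \cite{Kel1}. This simplex tiles space when $n=2,3$. That gives the optimal densities $3/\pi$, due to L.~Fejes T\'oth \cite{FT}, and $0.853\ldots$, which goes back to the 1964 paper of B\"or\"oczky and Florian \cite{BF}. For $n\geq4$ it does not tile, and to our knowledge the optimal density has not been determined in any such dimension. The best packings known for $4\leq n\leq 9$ are tabulated by Kozma and Szirmai \cite{KS}, who optimise over packings arising from Coxeter simplex tilings. For $n=9$ their table places the optimum between
\[\frac{1}{4\zeta(5)}=0.24109\ldots\qquad\text{and}\qquad d_9(\infty)=0.2428\ldots.\]

\subsection{Key Results}
We show that the lower value is the true one. Let $\cE$ be the packing of $\hyp^9$ by the horoballs of the primitive null vectors of $I\!I_{9,1}$, described explicitly in Section \ref{sec:E10}. It is the analogue of the Ford circles in which the $E_8$ lattice replaces the integers.

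\begin{theorem*}[Horoball Packing in Dimension Nine]
In any horoball packing of $\hyp^9$, every horoball has density at most $1/(4\zeta(5))$ in its Dirichlet--Voronoi cell. Every horoball of $\cE$ has exactly this density.
\end{theorem*}

\noindent No symmetry is assumed. When there is a symmetry group of finite covolume, we also obtain uniqueness.

\begin{theorem*}[Cusp Density and Uniqueness]
Let $M$ be a complete hyperbolic $9$-manifold or orbifold of finite volume, and let $C$ be a union of embedded horoball cusp neighbourhoods with disjoint interiors. Then
\[\vol(M)\geq 4\zeta(5)\vol(C),\]
with equality if and only if $C$ lifts to a packing congruent to $\cE$.
\end{theorem*}

\noindent Both statements come from a sharp inequality for overlapping Euclidean balls.

\begin{theorem*}[The Mean Value Inequality]
Take finitely many balls in $\R^8$, with centres $\pP_i$ and squared radii $\rho_i\leq1$, such that $|\pP_i-\pP_j|^2\geq\rho_i+\rho_j$ for $i\neq j$. On their union put $\Psi(\pX)=\max_i(\rho_i-|\pX-\pP_i|^2)$. Then the mean of $16(1+\Psi)^{-4}$ over the union is at least $4\zeta(5)$.
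\end{theorem*}

\noindent Viazovska's solution of the sphere packing problem in $\R^8$ \cite{Via} limits how many horoballs can touch a given one per unit area of its boundary. That count does not determine the volume of the cell, and we do not use her theorem or any Fourier analysis. Our argument is local.

We cut the union of the balls into pieces indexed by flags. Two kinds of piece occur for $\cE$: those from the simplices of $E_8$, which are denser than average, and those from its cross-polytopes, which are less dense. Around a face of codimension two they subtend angles $\varphi_S$ and $\varphi_C$ with
\[2\varphi_S+4\varphi_C=2\pi.\]
This relation lets us balance the two kinds exactly, by charging each piece for its angle. Pieces of intermediate shape could upset the balance. However, a distorted simplex has many distorted faces, and averaging over those faces gives more than enough volume to compensate.

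The dissection descends from those of Rogers \cite{Rog} and B\"or\"oczky \cite{Bor}. We truncate it at the hyperbolic counterpart of the radius $\sqrt2$ introduced by Marchal \cite{Mar} for the Kepler conjecture. Corrections shared around faces of codimension two appear in Hales' proof of that conjecture \cite{Hal}, and Bezdek \cite{Bez} used two-dimensional faces of truncated Voronoi cells to improve Rogers' Euclidean bound in dimensions $8$ and above. The new steps are the transfer inequality of Section \ref{sec:Transfer} and the sharp analysis of Section \ref{sec:Ridges}. Each numerical estimate below is the evaluation of an explicit elementary expression, and can be checked with a pocket calculator.

\section{Horoballs, Lambda Lengths, and Ball Systems}
\subsection{Packings and Density}
We use the upper half-space model of $\hyp^9$, with points $(z;\pX)$ for $z>0$ and $\pX\in\R^8$. Write $\Omega_R$ for the ball of radius $R$ about the origin of $\R^8$. The following is the standard notion of density for horoballs; see \cite{Bor}, \cite{Kel1}, \cite{KS}.

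\begin{definition}[Density]
A \emph{horoball packing} is a family $\cB$ of horoballs with disjoint interiors. The \emph{Dirichlet--Voronoi cell} $D(B)$ of $B\in\cB$ consists of the points whose signed distance to $B$ is at most their signed distance to every other member of $\cB$. Choosing coordinates in which $B=\{z\geq1\}$, the \emph{density} of $B$ is
\[\operatorname{dens}(B)=\limsup_{R\to\infty}\frac{\vol(B\cap\{\pX\in\Omega_R\})}{\vol(D(B)\cap\{\pX\in\Omega_R\})}.\]
\end{definition}

\subsection{From Lambda Lengths to Euclidean Balls}
In the correspondence of \cite{Zym}, the horoball $B=\{z\geq1\}$ has spinor $(1,0)$. A horoball $B_i$ with spinor $(\xi_i,\eta_i)$ has centre $\pV_i=\xi_i\eta_i^{-1}$ and Euclidean diameter $d_i=|\eta_i|^{-2}$. The lambda length from $B$ to $B_i$ is $\eta_i$, and from $B_i$ to $B_j$ it is $\eta_i^*(\pV_i-\pV_j)\eta_j$. So for the other members of a packing containing $B$, the condition $|\lambda|\geq1$ reads
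\begin{equation}\label{eq:packing}
d_i\leq1,\qquad |\pV_i-\pV_j|^2\geq d_id_j\quad(i\neq j).
\end{equation}
These inequalities, which also follow from Pythagoras' theorem, are all that we use about the packing.

\begin{definition}[Ball System]
A \emph{ball system} is a locally finite family of open balls in $\R^8$, with centres $\pP_i$ and squared radii $\rho_i\in(0,1]$, such that $|\pP_i-\pP_j|^2\geq\rho_i+\rho_j$ for $i\neq j$. We put
\[\psi_i(\pX)=\rho_i-|\pX-\pP_i|^2,\qquad \Psi=\max(0,\sup_i\psi_i),\]
so the union of the balls is $\{\Psi>0\}$. The system is \emph{periodic} if it is invariant under a lattice of translations of rank $8$.
\end{definition}

\begin{lemma}\label{lem:reduction}
The horoballs with $d_i>1/2$ give a ball system with $\pP_i=\sqrt2\,\pV_i$ and $\rho_i=2d_i-1$, which we call the ball system of $B$. It satisfies
\[\frac1{\operatorname{dens}(B)}\geq\liminf_{R\to\infty}\frac1{\vol\Omega_R}\int_{\Omega_R}16(1+\Psi)^{-4},\]
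with equality if the closed balls cover $\R^8$.
\end{lemma}
\begin{proof}
By \eqref{eq:packing}, $|\pP_i-\pP_j|^2\geq2d_id_j=\rho_i+\rho_j+2(1-d_i)(1-d_j)$. As also $2d_id_j>1/2$, the family is a ball system. The signed distances from $(z;\pX)$ to $B$ and $B_i$ are $-\log z$ and $\log\big((z^2+|\pX-\pV_i|^2)/(d_iz)\big)$. Hence $D(B)$ is defined by $z^2\geq d_i-|\pX-\pV_i|^2$ for all $i$. It therefore contains the region $2z^2\geq1+\Psi(\sqrt2\,\pX)$, and equals this region if the closed balls cover. Now integrate $z^{-9}\,dz$.
\end{proof}

\subsection{The Packing $\cE$}\label{sec:E10}
Scale the $E_8$ lattice to have minimal distance $\sqrt2$ and covolume $1$. The lattice $I\!I_{9,1}$ consists of the triples $(v,m,m')\in E_8\times\Z\times\Z$, with the quadratic form $|v|^2-2mm'$. The packing $\cE$ consists of $\{z\geq1\}$ and, for each primitive null vector with $m>0$, the horoball with centre $v/(\sqrt2\,m)$ and diameter $1/m$. It is a packing because
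\[|\lambda_{12}|^2=m_1m_2'+m_1'm_2-v_1\cdot v_2\]
is a positive integer for any two of its members.

The Coxeter group $[3^{6,2,1}]$, which is the Weyl group of $E_{10}$, acts on $I\!I_{9,1}$ and preserves $\cE$. Its fundamental simplex has a single ideal vertex, whose stabiliser is the affine Weyl group of $E_8$ \cite[Chapter 27]{CS}. So the action on $\cE$ is transitive. The simplex has volume $\zeta(5)/22295347200$ by \cite{JKRT}. The quotient of a horoball by its stabiliser has volume $\frac18\cdot\frac1{16}\cdot\frac1{696729600}$, where $696729600$ is the order of the Weyl group of $E_8$. Taking the ratio, every member of $\cE$ has density $1/(4\zeta(5))$, as computed in \cite{KS}.

The ball system of $\{z\geq1\}$ in $\cE$ consists of the unit balls about the points of $E_8$. We call it the \emph{$E_8$ system}. Since $E_8$ has covering radius $1$, Lemma \ref{lem:reduction} gives the following.

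\begin{corollary}\label{cor:E8mean}
For the $E_8$ system, the mean of $16(1+\Psi)^{-4}$ is $4\zeta(5)$.\qed
\end{corollary}

\section{Faces, Flags, and Scores}
\noindent\textbf{Until the end of Section \ref{sec:Ridges} we fix a ball system which is finite or periodic.} In the periodic case all sums and integrals are taken modulo the lattice of translations, which acts freely on non-empty finite sets of balls.

\subsection{Faces}
Define the symmetric matrix $Z$ by
\[Z_{ij}=\tfrac12\left(\rho_i+\rho_j-|\pP_i-\pP_j|^2\right).\]
Then $Z_{ii}\leq1$ and $Z_{ij}\leq0$ for $i\neq j$, so $N=I-Z$ has non-negative entries. For every point $\pX$,
\begin{equation}\label{eq:gram}
(\pP_i-\pX)\cdot(\pP_j-\pX)=Z_{ij}-\tfrac12\big(\psi_i(\pX)+\psi_j(\pX)\big).
\end{equation}
In particular, if the entries of each of $u$ and $v$ sum to zero, then
\begin{equation}\label{eq:sumzero}
\Big(\sum u_i\pP_i\Big)\cdot\Big(\sum v_j\pP_j\Big)=u^TZv.
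\end{equation}
A \emph{face} is a non-empty set $\tau$ of indices whose open balls have a common point. We write $Z_\tau$ and $N_\tau$ for principal submatrices, and $\one$ for a column of ones.

\begin{lemma}\label{lem:faces}
A non-empty finite set $\tau$ is a face if and only if $Z_\tau$ is positive definite. In that case:
\begin{enumerate}[label=\roman*)]
\item The centres $\pP_i$, $i\in\tau$, are affinely independent, so $|\tau|\leq9$.
\item $Z_\tau^{-1}=\sum_{\ell\geq0}N_\tau^\ell$, so the entries of $w=Z_\tau^{-1}\one$ are at least $1$.
\item Put $W(\tau)=\sum w_i$ and $\pO_\tau=\sum w_i\pP_i/W(\tau)$. Then $\psi_i(\pO_\tau)=1/W(\tau)$ for $i\in\tau$, and $\psi_i(\pO_\tau)<0$ for $i\notin\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $b$ is a probability vector on $\tau$, then \eqref{eq:gram} gives
\begin{equation}\label{eq:bZb}
b^TZb=\sum b_i\psi_i(\pX)+\Big|\pX-\sum b_i\pP_i\Big|^2.
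\end{equation}
For a face this is positive, as we may take $\pX$ in all of its balls. Replacing the entries of a vector $u$ by their absolute values does not increase $u^TZu$, so $Z_\tau$ is positive definite.

Now assume $Z_\tau$ is positive definite. Then i) follows from \eqref{eq:sumzero}. The largest eigenvalue of $N_\tau$ is less than $1$, and is the spectral radius by the Perron--Frobenius theorem; this gives ii). For iii) take $b=w/W(\tau)$ and $\pX=\pO_\tau$. Multiply \eqref{eq:gram} by $b_j$, sum over $j$, and use \eqref{eq:bZb} to find
\[\psi_i(\pO_\tau)=2(Zb)_i-1/W(\tau).\]
Here $(Zb)_i=1/W(\tau)$ for $i\in\tau$, and $(Zb)_i\leq0$ otherwise. This proves iii), which in turn shows that $\tau$ is a face.
\end{proof}

\begin{definition}[Level and Defect]
For a face $\tau$ with $k$ elements, its \emph{level}, \emph{defect} and \emph{reduced defect} are
\[h(\tau)=\frac1{W(\tau)},\qquad x(\tau)=W(\tau)-k=\sum_{\ell\geq1}\one^TN_\tau^\ell\one,\qquad f(\tau)=\frac{x(\tau)}{1+x(\tau)}.\]
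We write $\vol(\tau)$ for the $(k-1)$-dimensional volume of the simplex spanned by its centres.
\end{definition}
\noindent The defect is non-negative and does not decrease when the face is enlarged. It vanishes exactly when the face consists of unit balls at the vertices of a regular simplex of edge $\sqrt2$.

\subsection{Flags}
The \emph{dual cell} of a face $\tau$ with $k$ elements is
\[V_\tau=\{\pX : \psi_i(\pX)=\Psi(\pX)>0\text{ for all }i\in\tau\}.\]
It lies in the $(9-k)$-dimensional affine space through $\pO_\tau$ perpendicular to the simplex of $\tau$, and on it
\begin{equation}\label{eq:radial}
\Psi(\pX)=h(\tau)-|\pX-\pO_\tau|^2.
\end{equation}
It is the intersection of a ball with finitely many half-spaces, and by Lemma \ref{lem:faces} iii) it has $\pO_\tau$ in its relative interior. For $k\leq8$ its relative boundary consists of the cells $V_{\tau\cup a}$ of the faces with one more element, together with the \emph{free boundary}, where $\Psi=0$. Two such cells meet only in $V_{\tau\cup a\cup b}$, which is empty or has lower dimension.

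\begin{definition}[Flag]
A \emph{flag} is a chain of faces $\tau_1\subset\dots\subset\tau_m$ with $|\tau_k|=k$, together with an \emph{end}. The end is the free boundary of $V_{\tau_m}$ if $m\leq7$, one free endpoint of the segment $V_{\tau_8}$ if $m=8$, and the point $\pO_{\tau_9}$ if $m=9$. The \emph{piece} of the flag is obtained by coning the end to $\pO_{\tau_m},\dots,\pO_{\tau_1}$ in turn. We discard flags whose pieces have no volume.

For $k\leq m$, let $h_k,x_k,f_k$ be the level, defect and reduced defect of $\tau_k$. For $m<k\leq9$ put $h_k=0$, $x_k=\infty$ and $f_k=1$. For a function $u$ on flags, $\int u$ denotes the sum of its values weighted by the volumes of the pieces.
\end{definition}
\noindent Each dual cell is a cone over its boundary, so the pieces tile $\{\Psi>0\}$ up to a null set. For every flag and every $k$ we have $0\leq h_k\leq1/k$ and
\begin{equation}\label{eq:delta}
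\delta_k:=\frac1k-h_k=\frac{f_k}{k}\big(1-(k-1)h_k\big).
\end{equation}

\begin{lemma}\label{lem:weights}
Fix the upper part $\tau=\tau_k\subset\dots\subset\tau_m$ of a flag and its end. Let $v$ be the $(9-k)$-dimensional volume of the part of $V_\tau$ obtained by coning the end to $\pO_{\tau_m},\dots,\pO_{\tau_k}$, with $v=1$ if $k=9$. The pieces of the flags with this upper part have total volume $v\vol(\tau)/\binom{8}{k-1}$. If $k\geq2$, the fraction of this volume with $\tau_{k-1}=\tau\setminus j$ is $w_j/W(\tau)$, which is at least $h(\tau)$.
\end{lemma}
\begin{proof}
A piece has volume $v\prod_{i<k}|\pO_{\tau_{i+1}}-\pO_{\tau_i}|/(9-i)$. The point $\pO_\tau$ lies inside the simplex of $\tau$, and its orthogonal projection to the facet $\tau\setminus j$ is $\pO_{\tau\setminus j}$. So the simplices $\pO_{\tau_1}\cdots\pO_{\tau_k}$, which have volumes $\prod_{i<k}|\pO_{\tau_{i+1}}-\pO_{\tau_i}|/(k-1)!$, tile the simplex of $\tau$. Those with $\tau_{k-1}=\tau\setminus j$ tile the cone from $\pO_\tau$ over that facet. The share of this cone is the $j$th barycentric coordinate of $\pO_\tau$.
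\end{proof}

\subsection{The Score of a Flag}
Let $T_1\leq\dots\leq T_8$ be eight independent uniform points of $[0,1]$ put in order, and let $T_0=0$, $T_9=1$. For $h=(h_1,\dots,h_9)$ with $0\leq h_k\leq1/k$ define
\[\cA(h)=16\,\Ex\Big(1+\sum_{j=1}^9(T_j^2-T_{j-1}^2)h_{10-j}\Big)^{-4}.\]

\begin{lemma}\label{lem:profile}
The mean of $16(1+\Psi)^{-4}$ over the piece of a flag with levels $h$ is $\cA(h)$.
\end{lemma}
\begin{proof}
The cone with apex $\pO_{\tau_k}$ has dimension $d=9-k$. A uniform point in it is $\pO_{\tau_k}+R_d(\pX'-\pO_{\tau_k})$, where $\pX'$ is uniform in the base and $R_d$ is independent of $\pX'$ with density $dR^{d-1}$ on $[0,1]$. By \eqref{eq:radial}, the value of $\Psi$ there is $(1-R_d^2)h_k+R_d^2\Psi(\pX')$. Iterate this, noting that $\Psi=0$ on a free end and that the products $R_8R_7\cdots R_j$ have the same joint law as the $T_j$.
\end{proof}

\begin{definition}[Score]
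A flag has \emph{type $S$} if its levels are $h^S=(1,\frac12,\dots,\frac18,\frac19)$, and \emph{type $C$} if they are $h^C=(1,\frac12,\dots,\frac18,0)$. The \emph{score} of a flag with levels $h$ is
\[F(h)=\frac{\cA(h)-\cA(h^S)}{9\big(\cA(h^C)-\cA(h^S)\big)}.\]
\end{definition}
\noindent Thus type $S$ has score $0$ and type $C$ has score $1/9$. A flag has one of these types exactly when $x_8=0$ and $x_9\in\{0,\infty\}$. The evident inequality $F\geq0$ gives B\"or\"oczky's bound.

\subsection{Example Computation for $E_8$}
In the $E_8$ system, two open balls meet only if their centres are $\sqrt2$ apart, so every face has defect zero. The function $\Psi$ vanishes only at isolated points, so every flag has $m\geq8$ and is of type $S$ or $C$. The pieces of type $S$ fill the simplicial Delaunay cells. There are $1920$ of these per lattice point \cite[Chapters 4 and 21]{CS}, each of volume $3/8!$, so they fill $1/7$ of space. By Corollary \ref{cor:E8mean},
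\[4\zeta(5)=\tfrac17\cA(h^S)+\tfrac67\cA(h^C),\]
and the mean score is $2/21$. Returning to a general system, Lemma \ref{lem:profile} now gives
\begin{equation}\label{eq:goal}
\int_{\{\Psi>0\}}\big(16(1+\Psi)^{-4}-4\zeta(5)\big)=9\big(\cA(h^C)-\cA(h^S)\big)\int\Big(F-\frac2{21}\Big).
\end{equation}
Our task is to show that the last integral is non-negative.

\section{Linear Estimates and Transfers}\label{sec:Transfer}
\subsection{A Lower Bound for the Score}
We first replace the score by an elementary function that agrees with it on types $S$ and $C$.

\begin{proposition}\label{prop:linear}
With $(a_2,\dots,a_8)=(5.1,\ 5.6,\ 5.25,\ 4.55,\ 3.75,\ 2.85,\ 1.92)$, every flag satisfies
\[F\geq\delta_9-\tfrac1{33}f_9h_9+\sum_{k=2}^8a_k\delta_k.\]
\end{proposition}
\begin{proof}
We use two standard facts about $n$ ordered uniform points $U_1\leq\dots\leq U_n$, whose spacings $D_1,\dots,D_{n+1}$ have a Dirichlet law. First, weighting by $D_aD_b$ and renormalising gives the law in which the $i$th point is point number $i+[i\geq a]+[i\geq b]$ out of $n+2$ ordered uniform points; square brackets here denote indicators. Second, for $i\leq j$,
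\begin{equation}\label{eq:moments}
\Ex U_i^2=\frac{i(i+1)}{(n+1)(n+2)},\qquad \Ex U_i^2U_j^2=\frac{i(i+1)(j+2)(j+3)}{(n+1)(n+2)(n+3)(n+4)}.
\end{equation}
From now on $n=10$. Put $c_l=1/((9-l)(10-l))$ and, for $0\leq\delta\leq1/9$,
\[Y_\delta=1-\sum_{l=1}^8c_lU_{l+2}^2-\delta U_3^2,\qquad u(\delta)=\Ex(1+Y_\delta)^{-5}.\]
Let $\bar u$ be the mean of $u$ on $[0,1/9]$. By \eqref{eq:moments}, $\Ex Y_{1/18}<0.378$, so Jensen's inequality gives $\bar u>1.378^{-5}>0.2$.

\emph{The derivatives.} In terms of the spacings of the $T_l$, the weight $T_j^2-T_{j-1}^2$ is $D_j^2+\sum_{i<j}2D_iD_j$. This is a sum of $j$ terms, each of mean $1/45$. Differentiate $\cA$, sum by parts and apply the first fact. For $H(\delta)=F(1,\dots,\frac18,\frac19-\delta)$, and for $2\leq j\leq8$, we get
\begin{equation}\label{eq:derivs}
H'(\delta)=\frac{u(\delta)}{\bar u},\qquad -\frac{\partial F}{\partial h_{10-j}}(h^S)=\frac{j}{\bar u}\,\Ex(1+Y_0+\Delta_j)^{-5}.
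\end{equation}
Here $\Delta_j=\sum_{l<j}c_l\big(U_{l+2}^2-U_{l+[l\geq i]}^2\big)$, with $i$ independent and uniform in $\{1,\dots,j\}$. By \eqref{eq:moments},
\[66\,\Ex\Delta_j=\sum_{l<j}c_l\Big(2l+3-\frac{l(l+1)}j\Big).\]
For $j=2,\dots,8$ these sums are at most
\begin{equation}\label{eq:sums}
0.056,\quad0.150,\quad0.304,\quad0.558,\quad0.995,\quad1.806,\quad3.582.
\end{equation}

\emph{An error bound.} Let $\Pi$ be a quadratic form with non-negative coefficients in the spacings of the $U_i$. We claim that
\begin{equation}\label{eq:error}
\Ex\big(\Pi\,(1+Y_\delta)^{-6}\big)\leq0.24\,\Ex\Pi.
\end{equation}
It is enough to treat a monomial. After weighting by it, $U_i\leq U'_{i+2}$ for twelve ordered uniform points $U'_i$. As $c_1+\delta\leq1/8$, we then have
\[Y_\delta\geq Y:=1-\tfrac18(U'_5)^2-\sum_{l=2}^8c_l(U'_{l+4})^2\geq0.\]
Formula \eqref{eq:moments} for twelve points gives $\Ex(1-Y)=121.9/182$ and $\Ex(1-Y)^2=20104.12\ldots/43680$. So the first two moments of $Y$ are $e_1=0.33021\ldots$ and $e_2=0.12069\ldots$. The function $(1+y)^{-6}$ has negative third derivative. On $y\geq0$ it therefore lies below the quadratic that meets it at $0$ and is tangent to it at $e_2/e_1$. Taking expectations,
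\[\Ex(1+Y)^{-6}\leq1-\frac{e_1^2}{e_2}+\frac{e_1^2}{e_2}\Big(1+\frac{e_2}{e_1}\Big)^{-6}<0.237,\]
which proves \eqref{eq:error}.

\emph{Conclusion.} As $\Ex U_3^2=1/11$, \eqref{eq:error} gives $H''\leq 5\cdot0.24/(11\bar u)\leq6/11$. Since $H(0)=0$ and $H(1/9)=1/9$, it follows that $H(\delta)\geq\delta-\frac3{11}\delta(\frac19-\delta)$. Thus $H'(0)\geq32/33$. As $\delta_9\leq f_9/9$, we also have $H(\delta_9)\geq\delta_9-\frac1{33}f_9h_9$. By convexity, $(1+Y_0+\Delta_j)^{-5}\geq(1+Y_0)^{-5}-5\Delta_j(1+Y_0)^{-6}$. So \eqref{eq:derivs}, \eqref{eq:error} and \eqref{eq:sums} give
\[-\frac{\partial F}{\partial h_{10-j}}(h^S)\geq j\Big(\frac{32}{33}-6\,\Ex\Delta_j\Big)\geq a_{10-j}.\]
Finally, each $-\partial F/\partial h_k$ is positive and increases when any level decreases. Starting from $h^S$, lower the ninth level to $h_9$ and then lower the others.
\end{proof}

\subsection{Deleting a Vertex}
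If a face with $k$ elements has one long edge, then $k-2$ of its facets contain that edge and share its defect. The next lemma shows that this is the worst case.

\begin{lemma}\label{lem:delete}
For a face $\tau$ with $k\geq2$ elements, $\sum_{j\in\tau}f(\tau\setminus j)\geq(k-2)f(\tau)$.
\end{lemma}
\begin{proof}
Write $x=x(\tau)$ and $N=N_\tau$, and assume $x>0$. Put $y=w-\one=Nw$, and let $\ell$ be the Euclidean length of $y$. The entries of $y$ are non-negative with sum $x$, so $w^TNw=x+\ell^2$. Let $N^j$ be $N$ with row and column $j$ replaced by zeros, and put
\[\pi_j=\frac{w^TN^jw}{w^TNw}\in[0,1].\]
Every entry of $N$ survives in at least $k-2$ of the $N^j$, so $\sum\pi_j\geq k-2$. Fix $j$, and define $\hat x\in[0,x]$ by $\hat x/(1+\hat x)=\pi_jx/(1+x)$. It suffices to show that $x(\tau\setminus j)\geq\hat x$.

The matrix $I-N^j$ is positive definite. So for every vector $v$,
\[x(\tau\setminus j)=\one^T(I-N^j)^{-1}\one-k\geq2\,\one^Tv-v^T(I-N^j)v-k=v^TN^jv-|v-\one|^2.\]
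If $\hat x\geq\ell$, take $v=w$. The right side is $\pi_jx-(1-\pi_j)\ell^2\geq\pi_jx-(1-\pi_j)x\hat x=\hat x$.

If $\hat x<\ell$, take $v=\one+(\hat x/\ell)y$. As $y_i\leq\ell$, we have $v_i\geq w_i(1+\hat x)/(1+\ell)$. Also $(x+\ell^2)/(1+\ell)^2\geq x/(1+x)$, which rearranges to $(x-\ell)^2\geq0$. The right side is therefore at least
\[\pi_j\frac{x}{1+x}(1+\hat x)^2-\hat x^2=\hat x.\qedhere\]
\end{proof}

\begin{corollary}[Transfer Inequality]\label{cor:transfer}
Let $2\leq k\leq9$, and let $\mu\geq0$ be any function of $x_k$. Then
\[\int\mu\,\big(f_{k-1}-(k-2)h_kf_k\big)\geq0.\]
\end{corollary}
\begin{proof}
Flags with $m<k$ have $h_k=0$ and contribute non-negatively. Group the others by their upper parts from $\tau_k$ onwards. By Lemmas \ref{lem:weights} and \ref{lem:delete}, the mean of $f_{k-1}$ over each group is at least $(k-2)h_kf_k$.
\end{proof}

\subsection{The Modified Score}
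We use these inequalities to move score from the low faces of a flag to the high ones. Choose
\[(\mu_3,\dots,\mu_7)=(1.27,\ 1.04,\ 0.84,\ 0.68,\ 0.55),\qquad \mu_8=\begin{cases}0.6&x_8\leq5,\\0.42&x_8>5,\end{cases}\qquad\mu_9=0.21,\]
and define the \emph{modified score}
\[F^*=F-\sum_{k=3}^9\mu_k\big(f_{k-1}-(k-2)h_kf_k\big)-0.41f_9h_9.\]
The last term is a reserve, to be spent in Section \ref{sec:four}. By Corollary \ref{cor:transfer} and Lemma \ref{lem:weights},
\begin{equation}\label{eq:reserve}
\int F\geq\int F^*+0.41\sum_{|\tau|=9}f(\tau)h(\tau)\vol(\tau).
\end{equation}

\begin{lemma}\label{lem:LK}
Every flag satisfies $F^*\geq L+K$, where
\begin{align*}
L&=\tfrac19f_9+0.14f_9h_9,\\
K&=f_8\big(0.03+(6\mu_8-1.68)h_8\big)+f_7\big(0.407+0.307h_7-\mu_8\big).
\end{align*}
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:linear} and \eqref{eq:delta}, and collect the terms containing each $f_k$. For $2\leq k\leq8$, taking $\mu_2=0$, the coefficient of $f_k$ is
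\[\frac{a_k}k\big(1-(k-1)h_k\big)+(k-2)\mu_kh_k-\mu_{k+1}.\]
For $k\leq6$ this is affine in $h_k\in[0,1/k]$. At $h_k=0$ it is $a_k/k-\mu_{k+1}>0$. At $h_k=1/k$ the first two terms sum to at least $1.275$, $1.045$, $0.848$, $0.686$, $0.557$ for $k=2,\dots,6$, so it is again positive. These terms may be dropped. The terms with $k=7,8$ give at least $K$. For $k=9$ we are left with $\frac19f_9+(1.47-\frac89-\frac1{33}-0.41)f_9h_9\geq L$.
\end{proof}
\noindent Since $f_7\leq f_8\leq f_9$, we have for finite $x_8$
\begin{equation}\label{eq:shortfall}
\frac2{21}-L\leq\frac2{21}-\frac{f_8}9=\frac{6-x_8}{63(1+x_8)}.
\end{equation}

\begin{proposition}\label{prop:far}
If $x_7\geq1$, then $F^*>2/21$.
\end{proposition}
\begin{proof}
If $x_8>5$, then $K\geq0.017f_8$ and $F^*\geq\frac56(\frac19+0.017)>\frac2{21}$. Otherwise $x=x_8$ lies in $[1,5]$. Using $f_7\leq f_8$ and $h_7\geq h_8$, we find $K\geq f_8(2.22h_8-0.163)$. By \eqref{eq:shortfall} it is enough that
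\[\frac{2.22x}{8+x}-0.163x-\frac{6-x}{63}>0.\]
The left side is concave. It exceeds $0.004$ at $x=1$ and $0.02$ at $x=5$.
\end{proof}

\section{Ridges, Polygons, and Angles}\label{sec:Ridges}
The remaining flags pass through a face $\sigma$ with seven elements and defect $\theta=x(\sigma)<1$. We call such a face a \emph{ridge}, and treat all the flags through one ridge together. Throughout, $s=W(\sigma)=7+\theta$.

\subsection{The Polygon of a Ridge}
Dilate the planar region $V_\sigma$ by $\sqrt s$ about $\pO_\sigma$. The result, the \emph{polygon} of $\sigma$, is a unit disc cut by some lines. It has one \emph{side} for each $a$ such that $\sigma\cup a$ is a face with eight elements. Put
\[t_a=W(\sigma\cup a),\qquad A_a=t_a-s\geq1.\]
By \eqref{eq:radial} the distance $p_a$ from the centre to this side satisfies
\[p_a^2=1-\frac s{t_a}=\frac{A_a}{s+A_a}\geq\frac1{s+1},\]
and the foot of the perpendicular is interior to the side. So the flags through $\sigma$ cut the polygon into two right triangles for each side, together with the sectors over the free arcs.

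A flag with $m\geq8$ gives a triangle. We write $p,t,A$ for the numbers attached to its side, $q$ for its other leg, and $\varphi=\arctan(q/p)$ for its angle at the centre. Its hypotenuse has square $1-sh_9$. A flag with $m=7$ gives the union of the sectors, and we write $\varphi$ for their total angle. By Lemma \ref{lem:weights}, the pieces over a given triangle, and those over the sectors, have total volumes
\begin{equation}\label{eq:mass}
M_\sigma\,pq\quad\text{and}\quad M_\sigma\,\varphi,\qquad\text{where }M_\sigma=\frac{\vol(\sigma)}{56s}.
\end{equation}

\begin{lemma}\label{lem:schur}
For distinct sides $a,b$ there is a number $\nu=\nu_{ab}\geq0$ such that the angle $\alpha_{ab}$ between their outward normals satisfies
\begin{equation}\label{eq:cos}
\cos\alpha_{ab}=p_ap_b-\frac{s\nu}{\sqrt{t_at_b}}=\frac{\sqrt{A_aA_b}-s\nu}{\sqrt{t_at_b}}.
\end{equation}
If $\nu<1$, then $\tau=\sigma\cup\{a,b\}$ is a face. In that case, with $r=W(\tau)$ and $G=Z_\tau^{-1}$,
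\begin{equation}\label{eq:simplex}
r-s=\frac{A_a+A_b+2\nu\sqrt{A_aA_b}}{1-\nu^2},\qquad \frac{M_\sigma\nu}{\vol(\tau)}=\frac{G_{ab}\sqrt{1-\nu^2}}{\sqrt{rs}}.
\end{equation}
\end{lemma}
\begin{proof}
For $i,j\in\{a,b\}$ put $S_{ij}=Z_{ij}-Z_{i\sigma}Z_\sigma^{-1}Z_{\sigma j}$ and $\gamma_i=1-Z_{i\sigma}w$, where $w=Z_\sigma^{-1}\one$. The signs of the entries of $Z$ and $Z_\sigma^{-1}$ give $S_{ab}\leq0$ and $\gamma_i\geq1$. Block inversion gives $S_{ii}>0$ and $A_i=\gamma_i^2/S_{ii}$. Define $\nu=-S_{ab}/\sqrt{S_{aa}S_{bb}}$.

Let $v^i$ be the vector equal to $1$ at $i$, to $-Z_\sigma^{-1}Z_{\sigma i}-\gamma_iw/s$ on $\sigma$, and to zero elsewhere. Its entries sum to zero, and $Zv^i$ is constant on $\sigma$. By \eqref{eq:sumzero}, $\pN_i=\sum_lv^i_l\pP_l$ is the perpendicular from the affine span of $\sigma$ to $\pP_i$, and so is an outward normal of side $i$. The same formula gives
\[\pN_i\cdot\pN_j=S_{ij}+\gamma_i\gamma_j/s.\]
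In particular $|\pN_i|^2=\gamma_i^2/(sp_i^2)$, and \eqref{eq:cos} follows.

If $\nu<1$, then the Schur complement $S$ is positive definite, hence so is $Z_\tau$. Block inversion gives $r-s=\gamma^TS^{-1}\gamma$, which is the first formula in \eqref{eq:simplex}. It also gives $G_{ab}=(S^{-1})_{ab}$, so that $G_{ab}\sqrt{1-\nu^2}=\nu/\sqrt{\det S}$. The Gram determinant of $\pN_a,\pN_b$ is $(r/s)\det S$. Hence
\[\vol(\tau)=\tfrac1{56}\vol(\sigma)\sqrt{(r/s)\det S}=M_\sigma\sqrt{rs\det S},\]
which gives the second formula.
\end{proof}

\subsection{Charging for Angle}
For types $S$ and $C$ we have $p^2=1/8$, with $q^2=7/72$ and $q^2=7/8$ respectively. Their angles
\[\varphi_S=\arctan(\sqrt7/3),\qquad\varphi_C=\arctan\sqrt7\]
satisfy $\varphi_S+2\varphi_C=\pi$. Because of this, the single constant
\[\Lambda=\frac{\sqrt7}{504(\varphi_C-\pi/3)}=0.032358\ldots\]
makes $F=\frac2{21}+\Lambda(\varphi-\frac\pi3)/(pq)$ hold for both types. This is the reason that our bound is sharp. We now compare this expression with the modified score of a general flag.

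\begin{lemma}\label{lem:counted}
For a flag through a ridge with $m\geq8$,
\[\frac2{21}+\Lambda\frac{\varphi-\pi/3}{pq}\leq L+0.006\,\theta.\]
The inequality is strict unless $x_9\in\{0,\infty\}$.
\end{lemma}
\begin{proof}
The function $(\varphi-\pi/3)/\sin2\varphi$ increases on $(0,\pi/2)$. Indeed, its derivative has the sign of $\sin2\varphi-2(\varphi-\pi/3)\cos2\varphi$. The subtracted term is positive only on $(\pi/4,\pi/3)$, where it is at most $\pi/12<\sin2\varphi$. So, keeping the hypotenuse fixed, we may reduce $p^2$ to $1/(s+1)$. Then
\[\omega:=\cot^2\varphi=\frac{1+(s+1)v}s\leq\frac97,\qquad\text{where }v=\frac1{1+x_9-\theta}\in[1-f_9,1].\]
Define $g$ by $g(\omega)=(\varphi-\pi/3)\cot\varphi$. The quantity to be bounded is $\frac2{21}+\Lambda(s+1)g(\omega)$.

We have $g'=-J/2$, where $J=\sin^2\varphi+(\frac\pi3-\varphi)\tan\varphi$. As a function of $\varphi$,
\[J'=\tan\varphi\cos2\varphi+(\tfrac\pi3-\varphi)\sec^2\varphi,\qquad J''=2\cos2\varphi-2\sec^2\varphi\,\big(1-(\tfrac\pi3-\varphi)\tan\varphi\big).\]
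So $J$ decreases on $[\pi/3,\pi/2)$. On $[\varphi_S,\pi/3]$ it is concave, since there $\cos2\varphi\leq1/8$ and $(\frac\pi3-\varphi)\tan\varphi<0.6$. Its values at the ends of this interval exceed $0.72$, while $J(0.9)<0.8$ and $0<J'(0.9)<0.1$. Hence $0.72<J<0.82$ on the interval. Finally $J(\varphi_C)=0.4457\ldots$. It follows that on $(0,9/7]$ the function $g$ lies below both of the lines
\[g(\tfrac97)-0.41(\omega-\tfrac97)\qquad\text{and}\qquad g(\tfrac17)-\tfrac12J(\varphi_C)(\omega-\tfrac17).\]
Each has the form $b_0-b_1\omega$ with $0<b_0<0.16$ and $0<b_1\leq0.41$. Since $(s+1)^2/s\geq64/7$ and $1/s\geq1/7-\theta/49$,
\[(s+1)(b_0-b_1\omega)\leq8\Big(b_0-b_1\frac{9-8f_9}7\Big)+\Big(b_0+\frac{b_1}{49}\Big)\theta.\]
Now $8\Lambda g(\frac97)=-\frac2{21}$, $8\Lambda g(\frac17)=\frac1{63}$, $64\Lambda/7=0.29584\ldots$ and $\Lambda(b_0+b_1/49)<0.006$. So the two lines together give
\[\frac2{21}+\Lambda(s+1)g(\omega)\leq\frac{f_9}9+\min\big(0.0102f_9,\ 0.0453(1-f_9)\big)+0.006\,\theta.\]
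The minimum is at most the average of its two entries with weights $9h_9$ and $1-9h_9$. That average is $0.1371f_9h_9$, and $0.1371<0.14$.
\end{proof}

\noindent If a polygon has at most three sides, the numbers $\varphi-\pi/3$ for its triangles and $\varphi$ for its sectors have a non-negative sum. To handle more sides, we count distant sides with a smaller weight.

\begin{definition}[Weights and Excess]
The \emph{weight} of a side is $\chi_a=\max(0,(3-A_a)/2)\in[0,1]$. The \emph{excess} of a ridge is $E_\sigma=\sum_a\chi_a-3$.
\end{definition}

\begin{proposition}\label{prop:flag}
A flag through a ridge satisfies $F^*>\frac2{21}+\Lambda$ if $m=7$. If $m\geq8$ and its side has weight $\chi$, then
\[F^*\geq\frac2{21}+(1-\theta)\Lambda\frac{\varphi-\chi\pi/3}{pq},\]
with strict inequality unless the flag has type $S$ or $C$.
\end{proposition}
\begin{proof}
Since $h_7>1/8$, we have $0.407+0.307h_7>0.445$. If $m=7$, Lemma \ref{lem:LK} then gives $F^*\geq\frac19+0.03>\frac2{21}+\Lambda$.

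Let $m\geq8$ and write $x=x_8\geq\theta$, so that $t=8+x$ and $A=1+x-\theta$. Split $\varphi-\chi\pi/3$ as $\chi(\varphi-\pi/3)+(1-\chi)\varphi$. Apply Lemma \ref{lem:counted} to the first part, and $\varphi/(pq)\leq1/p^2=t/A$ to the second. By Lemma \ref{lem:LK} it suffices to prove
\[K\geq\big(1-(1-\theta)\chi\big)\big(\tfrac2{21}-L\big)+(1-\theta)(1-\chi)\Lambda\frac tA+0.006\,\theta(1-\theta)\chi.\]
Multiply by $1+x$, and use \eqref{eq:shortfall} together with $(1+x)/A\leq1+\theta$ and $\Lambda<0.0324$.

If $x>5$, then $\chi=0$. The left side becomes at least $0.03x+0.84x/(8+x)\geq0.03x+0.32$. The right side becomes at most $(6-x)/63+\Lambda(8+x)\leq0.355+0.017x$, which is strictly smaller.

If $x\leq5$, we also use $\chi(1+x)\leq2$. It is then enough to show $D(x)\geq0$ on $[\theta,5]$, where
\begin{align*}
D(x)={}&0.03x+\frac{1.92x}{8+x}-0.155\,\frac{\theta(1+x)}{1+\theta}-0.012\,\theta(1-\theta)\\
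&-\big(1-(1-\theta)\chi\big)\frac{6-x}{63}-(1-\chi)(1-\theta^2)\Lambda(8+x).
\end{align*}
The first line is concave in $x$. On $[\theta,\theta+2]$ we have $1-\chi=(x-\theta)/2$, so the second line is a quadratic with leading coefficient $\frac12(1-\theta)\big(\frac1{63}-(1+\theta)\Lambda\big)<0$. On $[\theta+2,5]$ we have $\chi=0$, and the second line is affine. Thus $D$ is concave on both intervals, and three values remain to be checked.

At the first we use $1.92/(8+\theta)\geq0.24-0.03\theta$. At the second we use the chord bound $0.03x+1.92x/(8+x)\geq0.444+0.169(x-2)$ on $[2,3]$. At the second and third we use $\theta/(1+\theta)\leq(1+9\theta)/16$. This gives
\begin{align*}
D(\theta)&\geq\theta\big(0.115-0.03\theta-\tfrac1{63}(6-\theta)-0.012(1-\theta)\big)\geq0.005\,\theta,\\
D(\theta+2)&\geq0.037-0.19\,\theta+0.32\,\theta^2>0,\\
D(5)&\geq0.38-0.53\,\theta+0.42\,\theta^2>0,
\end{align*}
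the two quadratics having negative discriminant. So $D\geq0$, with equality only if $x=\theta=0$. In that case $\chi=1$, and the strictness statement follows from Lemma \ref{lem:counted}.
\end{proof}

\noindent The angles at the centre of a polygon sum to $2\pi$, and each side has two triangles. Multiplying by the volumes \eqref{eq:mass} and summing, we obtain
\begin{equation}\label{eq:ridge}
\int_{\tau_7=\sigma}\Big(F^*-\frac2{21}\Big)\geq-\frac{2\pi}3(1-\theta)\Lambda M_\sigma E_\sigma.
\end{equation}

\subsection{Ridges with Four Close Sides}\label{sec:four}
A ridge with positive excess may leave a deficit in \eqref{eq:ridge}. We show that it is surrounded by four simplices, and that these are distorted enough for the reserve in \eqref{eq:reserve} to cover the deficit.

\begin{lemma}\label{lem:four}
Suppose $E=E_\sigma>0$. Then exactly four sides have positive weight, and $E\leq1$. Order these four cyclically by their normals.
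\begin{enumerate}[label=\roman*)]
\item For consecutive $a,b$, the mean $\bar A=(A_a+A_b)/2$ satisfies $\bar A\leq2-E$ and $1-\nu_{ab}\geq0.36E\bar A$. In particular $\sigma\cup\{a,b\}$ is a face.
\item The sum of $\nu_{ab}$ over the four consecutive pairs is at least $3.76/s$.
\end{enumerate}
\end{lemma}
\begin{proof}
A side of positive weight has $A<3$, and so $p^2<0.3<\cos(2\pi/5)$. By \eqref{eq:cos} there are at most four such sides. As each has weight at most $1$, there are exactly four. Write $A_a=1+\epsilon_a$ for these. The four numbers $\epsilon_a\geq0$ have sum $2y$, where $y=1-E\in[0,1)$.

Put $\beta_{ab}=\arcsin(p_ap_b)$. From $p_a^2\leq A_a/(7+A_a)\leq\frac18+\frac7{64}\epsilon_a$ we get $p_ap_b\leq\frac18+\frac7{128}(\epsilon_a+\epsilon_b)$. Convexity of $\arcsin$ on $[\frac18,\frac{15}{64}]$ then gives
\[\beta_{ab}\leq0.1254+0.0557(\epsilon_a+\epsilon_b).\]
By \eqref{eq:cos}, the arc between consecutive normals $a,b$ is at least $\pi/2-\beta_{ab}$, and the four arcs sum to $2\pi$. Fix a consecutive pair and write $\bar A=1+e$, so that $0\leq e\leq y$. Applying the lower bound to the other three arcs, we find that this arc is at most
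\[\frac\pi2+0.3762+0.1114(2y-e)<\frac\pi2+0.6.\]
In particular it is less than $\pi$, and equals $\alpha_{ab}$. By concavity of the sine,
\[-\cos\alpha_{ab}\leq c:=0.368+0.104(2y-e).\]
Now \eqref{eq:cos} and the inequality of the means give $s\nu_{ab}\leq\bar A+c(s+\bar A)$. Therefore
\[\frac{1-\nu_{ab}}{\bar A}\geq\frac{1-c}{1+e}-\frac{1+c}7=\frac{0.528-0.208y}{1+e}+0.104-\frac{1+c}7.\]
The derivative of the right side in $e$ is at most $-0.32/4+0.015<0$, so its least value is at $e=y$. Using $0.736/(1+y)\geq0.66-0.34y$, that value is
\[\frac{0.736}{1+y}-0.104-\frac{1.368+0.104y}7\geq0.36(1-y).\]
This proves i).

For ii), we have shown $\pi/2-0.24\leq\pi/2-\beta_{ab}\leq\alpha_{ab}\leq\pi/2+0.6$. The mean of the sine over $[\pi/2-\beta_{ab},\alpha_{ab}]$ is therefore at least $\sin(0.6)/0.6>0.94$. By \eqref{eq:cos},
\[\frac{s\nu_{ab}}{s+1}\geq\cos\Big(\frac\pi2-\beta_{ab}\Big)-\cos\alpha_{ab}\geq0.94\Big(\alpha_{ab}-\frac\pi2+\beta_{ab}\Big).\]
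Sum over the four pairs, and use $\beta_{ab}\geq p_ap_b\geq1/(s+1)$.
\end{proof}

\begin{proposition}\label{prop:pay}
The reserve covers all the deficits:
\[\sum_{\sigma:\,E_\sigma>0}\frac{2\pi}3\big(1-x(\sigma)\big)\Lambda M_\sigma E_\sigma\leq0.41\sum_{|\tau|=9}f(\tau)h(\tau)\vol(\tau).\]
\end{proposition}
\begin{proof}
Let a ridge $\sigma$ of excess $E>0$ draw the amount
\[0.56(1-\theta)\Lambda E\,sM_\sigma\nu_{ab}\]
from each of the four faces $\tau=\sigma\cup\{a,b\}$ of Lemma \ref{lem:four}. Since $0.56\cdot3.76>2\pi/3$, it draws at least its term on the left. It remains to bound the total drawn from one face $\tau$.

Write $x=x(\tau)$, $r=9+x$, $Q=r-s$ and $\nu=\nu_{ab}$. By \eqref{eq:simplex}, $Q\leq2\bar A/(1-\nu)$. Hence $1-\nu^2\leq4\bar A/Q$, and Lemma \ref{lem:four} i) gives $EQ\leq2/0.36<5.6$. By \eqref{eq:simplex} again, the amount drawn by $\sigma$ is at most
\begin{equation}\label{eq:draw}
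\Big[1.12\,\Lambda(1-\theta)\sqrt s\,\sqrt{\bar A}\;E(1+x)\sqrt{r/Q}\Big]\,\frac{G_{ab}\vol(\tau)}{(1+x)r}.
\end{equation}
Here $1+x=Q-1+\theta\leq Q$ and $\sqrt{r/Q}\leq1+s/(2Q)$, so
\[E(1+x)\sqrt{r/Q}\leq E(Q+2.5+1.5\theta)\leq(5.6+2.5E)(1+\theta/5).\]
We also have
\[\sqrt s\leq\sqrt7\,(1+\theta/14),\qquad(1-\theta)(1+\theta/14)(1+\theta/5)\leq1,\qquad(5.6+2.5E)\sqrt{2-E}<8.5.\]
So the bracket in \eqref{eq:draw} is at most $1.12\cdot0.0324\cdot\sqrt7\cdot8.5<0.82$.

Each pair $\{a,b\}\subset\tau$ accounts for at most one draw. The entries of $G$ are non-negative with sum $9+x$, and its diagonal entries are at least $1$, so $\sum_{a<b}G_{ab}\leq x/2$. The total drawn from $\tau$ is thus at most
\[\frac{0.41\,x\vol(\tau)}{(1+x)r}=0.41f(\tau)h(\tau)\vol(\tau).\qedhere\]
\end{proof}

\section{Optimality, Uniqueness, and Cusp Density}
\subsection{The Mean Value Inequality}
\begin{theorem}\label{thm:mean}
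Every finite or periodic ball system satisfies
\[\int_{\{\Psi>0\}}\big(16(1+\Psi)^{-4}-4\zeta(5)\big)\geq0.\]
If equality holds for a non-empty periodic system, then it is congruent to the $E_8$ system.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:far} to the flags with $x_7\geq1$, and \eqref{eq:ridge} to the others. With \eqref{eq:reserve} and Proposition \ref{prop:pay}, this gives $\int(F-\frac2{21})\geq0$. By \eqref{eq:goal} the inequality follows.

Suppose equality holds. By the strictness in Propositions \ref{prop:far} and \ref{prop:flag}, every flag has type $S$ or $C$. Every face belongs to a flag. So all the balls have radius $1$, and two balls that meet have centres $\sqrt2$ apart; call such centres neighbours.

The polygon of a ridge now has no sectors. It has an even number of triangles, and those of type $S$ come in pairs sharing a vertex inside the disc. So there are $2i$ of type $S$ and $2j$ of type $C$, where $i\varphi_S+j\varphi_C=\pi$. As $\varphi_S=0.722\ldots$ and $\varphi_C=1.209\ldots$, this forces $(i,j)=(1,2)$. It follows that types $S$ and $C$ occur in the ratio $1:2$ among the flags with a given $\tau_1$, and also among those with a given $\tau_1\subset\tau_2$.

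All pieces of one type are congruent simplices, since their successive edges are mutually perpendicular with squared lengths $h_k-h_{k+1}$. The pieces with a given $\tau_1$ fill the solid angle at $\pO_{\tau_1}$. Those with a given $\tau_1\subset\tau_2$ have bases that fill the solid angle at $\pO_{\tau_2}$ in $V_{\tau_2}$. So both numbers of flags are determined, and are the same as for the $E_8$ system. Their quotient is the number of neighbours of a centre, which is therefore $240$.

Bannai and Sloane \cite{BS} proved that $240$ vectors of length $\sqrt2$ in $\R^8$ with mutual angles at least $\pi/3$ form a copy of the $E_8$ root system. So the vectors from $\pP_i$ to its neighbours are the roots of a lattice $\mathcal L_i\cong E_8$. If $\pP_j$ is a neighbour, the vectors from $\pP_j$ to $\pP_i$ and to their $56$ common neighbours generate $\mathcal L_i$, and likewise $\mathcal L_j$. Thus $\mathcal L_i=\mathcal L_j$, and all points of $\pP_i+\mathcal L_i$ are centres. There are no others, since $E_8$ has covering radius $1<\sqrt2$.
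\end{proof}

\subsection{The Density of a Horoball}
\begin{theorem}\label{thm:density}
Every horoball $B$ in a horoball packing of $\hyp^9$ has $\operatorname{dens}(B)\leq1/(4\zeta(5))$. Equality holds for every horoball of $\cE$.
\end{theorem}
\begin{proof}
From the ball system of $B$, keep the finitely many balls that meet $\Omega_R$. This does not change $\Psi$ on $\Omega_R$, and the union of these balls lies in $\Omega_{R+2}$. The function $16(1+\Psi)^{-4}-4\zeta(5)$ is less than $16$, and is positive where $\Psi=0$. So Theorem \ref{thm:mean} gives
\[\int_{\Omega_R}\big(16(1+\Psi)^{-4}-4\zeta(5)\big)\geq-16\vol(\Omega_{R+2}\setminus\Omega_R).\]
Divide by $\vol\Omega_R$ and apply Lemma \ref{lem:reduction}. The density in $\cE$ was found in Section \ref{sec:E10}.
\end{proof}

\subsection{Cusped Orbifolds}
\begin{theorem}
Let $M=\hyp^9/\Gamma$ have finite volume, and let $C\subset M$ be a union of embedded horoball cusp neighbourhoods with disjoint interiors. Then $\vol(M)\geq4\zeta(5)\vol(C)$, with equality if and only if $C$ lifts to a packing congruent to $\cE$.
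\end{theorem}
\noindent Every $\Gamma$-invariant horoball packing arises in this way. Indeed, the quotient of each horoball by its stabiliser embeds in $M$ and so has finite volume, which makes its centre a cusp.
\begin{proof}
We may assume $C$ is non-empty. Let $\cB$ be the lifted packing. The stabiliser $\Gamma_B$ of each $B\in\cB$ is a crystallographic group, so the ball system of $B$ is periodic and
\[\operatorname{dens}(B)=\frac{\vol(B/\Gamma_B)}{\vol(D(B)/\Gamma_B)}.\]
Summed over the finitely many orbits of horoballs, the numerators give $\vol(C)$ and the denominators give $\vol(M)$. So Theorem \ref{thm:density} gives the inequality, and equality when $\cB$ is congruent to $\cE$.

Conversely, suppose equality holds. Then every $B\in\cB$ has density $1/(4\zeta(5))$. By Lemma \ref{lem:reduction} and Theorem \ref{thm:mean}, its ball system is congruent to the $E_8$ system, and the balls of that system correspond to the horoballs tangent to $B$. After an isometry, some horoball $B$ belongs to both $\cB$ and $\cE$ and is tangent to the same horoballs in each.

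Let $B'$ be one of these. Seen from $B'$, the horoball $B$ and the $240$ horoballs tangent to both $B$ and $B'$ give a lattice point and all its neighbours. These determine the lattice, so $B'$ too is tangent to the same horoballs in both packings. The tangency graph of $\cE$ is connected, because by the proof of Lemma \ref{lem:reduction} two of its cells that share a facet belong to tangent horoballs. Hence $\cE\subset\cB$. Every point of $\hyp^9$ is within distance $\log\sqrt2$ of a horoball of $\cE$, so there is no room for another horoball, and $\cB=\cE$.
\end{proof}

\appendix
\section*{Notation}
\begin{center}\small
\begin{tabular}{lp{0.68\textwidth}}
\hline
\textbf{Packings}&\\
$\cE$&The packing of $\hyp^9$ from $I\!I_{9,1}$\\
$D(B)$, $\operatorname{dens}(B)$&The Dirichlet--Voronoi cell and density of a horoball\\
$\pP_i$, $\rho_i$&Centres and squared radii in a ball system\\
$\psi_i$, $\Psi$&The functions $\rho_i-|\pX-\pP_i|^2$, and the positive part of their maximum\\
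\hline
\textbf{Faces and Flags}&\\
$Z$, $N$&The matrix $\frac12(\rho_i+\rho_j-|\pP_i-\pP_j|^2)$, and $I-Z$\\
$W(\tau)$&The sum of the entries of $Z_\tau^{-1}$\\
$\pO_\tau$, $V_\tau$&The centre and dual cell of a face\\
$h_k$, $x_k$, $f_k$, $\delta_k$&Level, defect, reduced defect, and $1/k-h_k$\\
$F$, $F^*$&The score and modified score\\
$L$, $K$&The two parts of the lower bound for $F^*$\\
\hline
\textbf{Ridges}&\\
$\theta$&The defect of a ridge\\
$s$, $t$, $r$&The values of $W$ on faces with $7$, $8$, $9$ elements\\
$p$, $q$, $\varphi$&The legs and central angle of a triangle in the polygon\\
$A$, $\chi$, $E$&The difference $t-s$, the weight of a side, and the excess\\
$\Lambda$&The charge per unit angle\\
\hline
\end{tabular}
\end{center}

\end{document}
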